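\documentclass[10pt,twoside]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathscr{Q}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\ffi}{\varphi}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\colim}{\operatornamewithlimits{colim}}

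\title[Forms over singular affine varieties]{Splitting and cancellation of forms\\ over singular affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a finitely generated algebra of dimension $d$ over an algebraically closed field, with no condition on its singularities or its characteristic.
We prove that a stably hyperbolic quadratic space over $A$ of rank at least $\max(4,2d-2)$ represents $1$ if and only if its Euler class vanishes in Fulton's Chow ring.
The hyperbolic case extends Murthy's splitting conjecture for projective modules of corank one to singular varieties.
We also prove that symplectic spaces of rank at least $d-2$ are determined by their Grothendieck-Witt classes.
The proofs rest on a rigidity theorem and a vanishing theorem which make $\A^1$-obstruction theory available on singular affine varieties.
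\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Hermitian $K$-theory of form categories of \cite{Sch21}, \cite{Sch24}, \cite{MS24} gives tools for computing Grothendieck-Witt groups of rings in which $2$ need not be a unit.
These groups see a form only after hyperbolic planes have been added to it.
To return to the forms themselves, one needs theorems which split off a standard summand and theorems which cancel it.
The classical ones \cite{Roy68}, \cite{Bas73} hold in a stable range given by the dimension of the ring.
Below that range the main tool has been $\A^1$-homotopy theory, which is a theory of smooth schemes.

In this paper we go below the stable range on arbitrary affine varieties.
Let $X=\Spec A$ be of finite type and of dimension $d$ over an algebraically closed field $k$.
Our invariants take values in Fulton's Chow cohomology groups \cite[\S 3]{Ful75}
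\begin{equation}
\label{eqn:Fulton}
\CH^n(X)=\colim_{X\to T}\CH^n(T),
\end{equation}
where the colimit runs over all maps to smooth affine $k$-schemes.
For smooth $X$ these are the usual Chow groups.
A stably hyperbolic quadratic space $(V,q)$ of rank $2n\geq 4$ over $A$ has an Euler class $e(V)\in \CH^n(X)$, defined up to sign.
The Splitting Theorem \ref{thm:Splitting} says that for $n\geq d-1$
\begin{equation}
\label{eqn:introQuad}
q(v)=1\ \text{ for some } v\in V \quad\Longleftrightarrow\quad e(V)=0.
\end{equation}
Applied to hyperbolic spaces, it shows that for a projective $A$-module $P$ of rank $n\geq d-1$
\begin{equation}
\label{eqn:introMurthy}
P\cong P'\oplus A\ \text{ for some } P' \quad\Longleftrightarrow\quad c_n(P)=0
\end{equation}
(Corollary \ref{cor:Murthy}).
Both statements can fail for $n=d-2$.
Our second result (Theorem \ref{thm:Symplectic}) is that the map
\begin{equation}
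\label{eqn:introSymp}
\{\text{symplectic spaces over $A$ of rank $\geq d-2$}\}/\text{isometry}\ \longrightarrow\ GW^{-}_0(A)
\end{equation}
to the Grothendieck-Witt group of alternating forms is injective.
In the same way, we show that the vector $v$ in (\ref{eqn:introQuad}) is unique up to an isometry of $V$ when $n\geq \max(3,d)$ (Theorem \ref{thm:Witt}).

Splitting in rank $n=d$ is well understood, also on singular varieties, through the work of Murthy \cite{Mur94}, Morel \cite{Mor12}, Schlichting \cite{Sch17} and Krishna \cite{Kri19}.
For smooth $X$ and $n=d-1$, statement (\ref{eqn:introMurthy}) is known as Murthy's splitting conjecture \cite{Mur99}.
It was proved by Asok and Fasel for $d=3,4$ in characteristic not $2$ \cite{AF14}, \cite{AF15}, and by Asok, Bachmann and Hopkins in characteristic $0$ as a consequence of their $\mathbb{P}^1$-Freudenthal theorem \cite{ABH23}.
Fasel and Yakerson \cite{FY26} have recently studied vector bundles on singular surfaces and threefolds by means of motivic Chern classes.
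We are not aware of an earlier Chern class criterion in corank one for singular varieties of arbitrary dimension.
As for (\ref{eqn:introSymp}), symplectic cancellation over smooth algebras is studied in \cite{PS23}.
The case of a sum of hyperbolic planes is treated in \cite{Sye24a}, \cite{Sye24b}, with restrictions on the characteristic and, for even $d$, on the singularities.

Our method is to embed $X$ in a smooth affine scheme $U$, to lift the form to $U$, and to run obstruction theory there.
The dimension of $U$ is large, so the obstruction groups have no reason to vanish.
In Part \ref{part:Coh} we show that the obstruction classes can nevertheless be killed by modifying $U$ while keeping $X$ fixed (Theorem \ref{thm:Vanishing}).
We also show that the higher cohomology of a strictly $\A^1$-invariant sheaf on the henselisation of $U$ along $X$ depends only on $X$ (Theorem \ref{thm:Rigidity}).
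This identifies the groups (\ref{eqn:Fulton}) with the Chow groups of the henselisation.
Part \ref{part:Forms} contains the applications to forms.
No Freudenthal theorem is used.

Several ingredients are taken from elsewhere.
Proposition \ref{prop:Moving} is a version of Chow's moving lemma, in the spirit of \cite{Lev06}, and its proof uses Gabber's effacement argument \cite{CTHK97}.
The modifications of $U$ are the dilatations familiar from N\'eron models \cite[\S 3.2]{BLR90}.
The idea of killing a secondary obstruction by showing that it is both torsion and divisible is due to Fasel \cite{Fas21}.
The divisibility arguments go back to \cite{Sus77}, \cite{FRS12}, and the rational computation in Lemma \ref{lem:Rational} follows \cite{AFH22}.
We leave two questions open.
We do not treat quadratic spaces with non-zero Witt class, and we do not know whether $\CH^{d-1}(X)$ injects into the corresponding motivic cohomology group of \cite{EM23}.

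\part{Cohomology near a singular affine variety}
\label{part:Coh}

\section{Twisted sheaves}

Throughout, $k$ is an algebraically closed field of arbitrary characteristic.
Schemes are separated and of finite type over $k$, except for semi-localisations and henselisations, on which cohomology is defined by passage to the colimit.
Sheaves and cohomology refer to the Nisnevich topology.
For a function $g$ on $U$, we write $U_g$ for the locus where $g$ is invertible and $H^i_g(U,-)$ for cohomology with support in $\{g=0\}$.

Recall that a sheaf of abelian groups $M$ on smooth $k$-schemes is {\em strictly $\A^1$-invariant} if all its cohomology presheaves are homotopy invariant.
We will use the following facts from \cite{Mor12}.
\begin{enumerate}
\item
Strictly $\A^1$-invariant sheaves are closed under kernels, cokernels, extensions and filtered colimits.
Exactness can be checked on finitely generated field extensions of $k$.
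The contraction $M\mapsto M_{-1}$ is exact.
\item
On a smooth scheme $U$, the Zariski and Nisnevich cohomology of $M$ agree.
They are computed by the flasque Gersten resolution, whose $i$-th term is the sum of the groups $H^i_x(U,M)\cong M_{-i}(k(x))$ over the points $x$ of codimension $i$.
\item
For $n\geq 1$, the sheaf of homomorphisms from the Milnor-Witt sheaf $K_n^{MW}$ to $M$ is $M_{-n}$.
We have $(K^{MW}_n)_{-j}=K^{MW}_{n-j}$, and similarly for the Milnor and Quillen $K$-theory sheaves $K^M_n$ and $K_n$.
\end{enumerate}

\begin{definition}
Let $U$ be smooth and let $M$ be strictly $\A^1$-invariant.
A {\em twisted sheaf of type $M$} on $U$ is a sheaf of abelian groups $\M$ on the category of smooth $k$-schemes with a map to $U$, such that every finite subset of $U$ has an open neighbourhood over which $\M$ is isomorphic to $M$.
A {\em support} of a class $y\in H^i(U,\M)$ is a closed subset on whose complement $y$ vanishes.
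\end{definition}

Twisted sheaves pull back along arbitrary maps of smooth schemes.
The statements in (2) are local and therefore hold for twisted sheaves.
Representing $y\in H^i(U,\M)$ by a Gersten cocycle, we see that every support of $y$ contains a support of codimension $\geq i$.

For a line bundle $L$, we denote by $K^{MW}_n(L)$ the twist of $K^{MW}_n$ by $L$, where $t\in\Gm$ acts through $\langle t\rangle\in K_0^{MW}$.
It depends on $L$ only modulo squares.
Since $k$ is algebraically closed, we have $K_0^{MW}(k)=\Z$, and the hyperbolic element $1+\langle -1\rangle$ equals $2$.
For a field $F\supset k$ and $n\geq 0$, the group $K^{MW}_n(F)/2$ is therefore the power $I^n(F)$ of the fundamental ideal in the Witt ring of symmetric bilinear forms, and $\eta$ induces the inclusion $I^{n+1}(F)\subset I^n(F)$.
This is due to Morel \cite{Mor04}; see \cite{Car23} for characteristic $2$.
Hence we have exact sequences
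\begin{equation}
\label{eqn:MW}
0\longrightarrow K^{MW}_{n+1}(L)/2 \stackrel{\eta}{\longrightarrow} K^{MW}_n(L)\longrightarrow K^M_n\longrightarrow 0.
\end{equation}

The following lemma contains the vanishing results we need on smooth varieties.

\begin{lemma}
\label{lem:Smooth}
Let $Y$ be smooth and affine of pure dimension $d\geq 3$, and let $g\in \OO(Y)$.
\begin{enumerate}
\item
If $M$ is strictly $\A^1$-invariant and $M_{-d}(k)$ is torsion, then $H^d_g(Y,M)=0$.
\item
For every prime $\ell$ we have $H^{d-1}_g(Y,K^{MW}_d/\ell)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A field $F$ of transcendence degree $d$ over $k$ is $C_d$.
Its $(d+1)$-fold Pfister forms are isotropic, hence metabolic, and so $I^{d+1}(F)=0$.
By (\ref{eqn:MW}), the sheaves $K^{MW}_d$ and $K^M_d$ agree on the small site of $Y$.

(1) Put $D=\{g=0\}$.
The group $H^d_g(Y,K^{MW}_d)=\CH_0(D)$ is divisible.
Indeed, every closed point of $D$ lies on a curve in $D$, and the Picard group of a smooth affine curve is a quotient of the group of points of a Jacobian.
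Now $H^d_g(Y,M)$ is generated by the classes of elements $m\in H^d_x(Y,M)\cong M_{-d}(k)$, where $x\in D$ is closed.
The class of $m$ lies in the image of the map $H^d_g(Y,K_d^{MW})\to H^d_g(Y,M)$ induced by $m:K^{MW}_d\to M$.
This map has divisible source and is killed by the order of $m$.
So it is zero.

(2) By the localisation sequence for $Y_g\subset Y$, it suffices to prove that $H^j(Y,K^M_d/\ell)=0$ for $j\geq d-2$ and for all $Y$ as in the lemma.

Assume first that $\ell$ is invertible in $k$.
By the norm residue theorem \cite{Voe11}, our group is the term $E_2^{j,d}$ of the Bloch-Ogus spectral sequence \cite{BO74} for $\mu_{\ell}^{\otimes d}$.
We have $E_2^{a,b}=0$ if $b>d$ or $a>b$.
So for $j\geq d-2$ no non-zero differential enters or leaves $E_2^{j,d}$, and this group is a subquotient of $H^{j+d}_{\text{\'et}}(Y,\mu_\ell^{\otimes d})$.
The latter vanishes because $Y$ is affine and $j\geq 1$.

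Assume now that $\ell=p$ is the characteristic.
By \cite{BK86} and \cite{GS88}, the sheaf $K^M_d/p$ is the kernel of $1-C:\Omega^d\to\Omega^d$, where $C$ is the Cartier operator.
It suffices to show that $1-C$ is surjective on $\Omega^d(Y)$ for all affine $Y$, since then the Zariski cohomology of $K^M_d/p$ vanishes in positive degrees.
Choose algebra generators $x_1,\dots,x_s$ of $\OO(Y)$ and finitely many module generators $\omega_j$ of $\Omega^d(Y)$.
Let $F_r$ be the $k$-span of the $x^{\alpha}\omega_j$ with $|\alpha|\leq r$.
The formula $C(a^p\omega)=aC(\omega)$ gives $C(F_r)\subset F_{r/p+c}$ for a constant $c$.
So $F_r$ is stable under $C$ for large $r$.
Identify $F_r$ with $k^N$, and let $\Phi$ raise each coordinate to the $p$-th power.
Then $C\Phi$ is linear.
Hence $(1-C)\Phi=\Phi-C\Phi$ is a finite morphism $\A^N\to\A^N$, and it is surjective.
\end{proof}

\section{The Rigidity Theorem}

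Let $X\subset U$ be a closed subscheme of a smooth affine scheme.
An {\em \'etale neighbourhood} of $X$ is an \'etale map $U'\to U$, with $U'$ affine, which is an isomorphism over $X$.
Their limit is the henselisation $X^h$.
Recall that a section over $X$ of a smooth affine $U$-scheme extends to some \'etale neighbourhood \cite[Tag 07M7]{Stacks}.
In the same way, sections of smooth affine schemes lift along any henselian pair.
Projective modules, quadratic spaces and symplectic spaces on $X$ lift to $X^h$, uniquely up to isomorphism.

\begin{theorem}[Rigidity]
\label{thm:Rigidity}
Let $M$ be strictly $\A^1$-invariant, let $T$ be smooth and affine, and let $y\in H^i(T,M)$ with $i\geq 1$.
If two maps $f,g:X^h\to T$ agree on $X$, then
$$f^*y=g^*y\ \in H^i(X^h,M).$$
\end{theorem}

We first treat maps which agree to second order along a support of $y$.

\begin{lemma}
\label{lem:SecondOrder}
Let $f_0,f_1:S\to T$ be maps of smooth affine schemes, let $h\in\OO(T)$, and put $a=f_0^*h$.
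Assume that $f_0\equiv f_1$ modulo $a^2$ and that $f_1^*h$ is a unit multiple of $a$.
Then
$$f_0^*=f_1^*:H^i_h(T,M)\to H^i_a(S,M).$$
\end{lemma}

\begin{proof}
Consider the closed subschemes $S\times\{0,1\}$ and $\{a^2=0\}\times \A^1$ of $S\times\A^1$.
Map the first to $T$ by $f_0\sqcup f_1$, and the second by the projection followed by $f_0$.
These maps agree on the scheme-theoretic intersection.
They glue to a map on the union, which extends to a map $F:\Omega\to T$ on an \'etale neighbourhood $\Omega$ of the union.
We have $F^*h=a(1+ab)$ for some $b\in\OO(\Omega)$.
Put $\Omega'=\Omega_{1+ab}$.
By excision and homotopy invariance, $F$ induces a map
$$H^i_h(T,M)\longrightarrow H^i_a(\Omega',M)\cong H^i_a(S\times\A^1,M)\cong H^i_a(S,M).$$
For $j=0,1$, the fibre of $\Omega'$ over $j\in \A^1$ is an open neighbourhood of $\{a=0\}$ in $S$ on which $F=f_j$.
So the displayed map equals both $f_0^*$ and $f_1^*$.
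\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Rigidity}]
We use a partition of unity, as in Quillen patching.
Write $X^h=\Spec R$ and $X=\Spec R/I$.
Since $i\geq 1$, the class $y$ is Zariski locally zero.
Choose $h_1,\dots,h_r$ generating the unit ideal of $\OO(T)$ such that $y$ vanishes on each $T_{h_j}$.
For a map $f:X^h\to T$, put
$$\mathfrak{a}_j(f)=(f^*h_1^2,\dots,f^*h_j^2)\subset R.$$
We prove by induction on $j$ that $f^*y=g^*y$ whenever $f\equiv g$ modulo $I\mathfrak{a}_j(f)$.
The case $j=0$ is trivial, and the case $j=r$ is the theorem.

Put $\mathfrak{a}=\mathfrak{a}_j(f)$, $\mathfrak{b}=\mathfrak{a}_{j-1}(f)$ and $\mathfrak{c}=(g^*h_j^2)$.
Since $g^*h_j^2-f^*h_j^2\in I\mathfrak{a}$, we have $\mathfrak{b}+\mathfrak{c}+I\mathfrak{a}=\mathfrak{a}$.
By Nakayama's lemma, $\mathfrak{b}+\mathfrak{c}=\mathfrak{a}$.
Therefore $f$ modulo $I\mathfrak{b}$ and $g$ modulo $I\mathfrak{c}$ glue to a map $\Spec R/(I\mathfrak{b}\cap I\mathfrak{c})\to T$.
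The pair $(R,I\mathfrak{b}\cap I\mathfrak{c})$ is henselian, so this map lifts to $e:X^h\to T$.
By induction, $f^*y=e^*y$.

The maps $g$ and $e$ agree modulo $I\cdot (g^*h_j)^2$.
In particular, $e^*h_j$ is a unit multiple of $g^*h_j$.
Both maps are defined on some \'etale neighbourhood $S$ of $X$ on which the hypotheses of Lemma \ref{lem:SecondOrder} hold for $h=h_j$.
As $y$ lifts to $H^i_{h_j}(T,M)$, we obtain $g^*y=e^*y$.
\end{proof}

\begin{corollary}
\label{cor:Fulton}
For $n\geq 1$, the natural map
$$\CH^n(X^h)=\colim_{U'}\CH^n(U')\longrightarrow \CH^n(X)$$
from the filtered colimit over the \'etale neighbourhoods to the group (\ref{eqn:Fulton}) is an isomorphism.
\end{corollary}

\begin{proof}
Extend a given map $X\to T$ to $X^h$.
By Theorem \ref{thm:Rigidity} for $M=K^M_n$, the resulting map $\CH^n(T)\to\CH^n(X^h)$ does not depend on the extension.
These maps are therefore compatible with maps $T\to T'$ under $X$, and they define the inverse.
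\end{proof}

Fulton allows smooth quasi-projective $T$ in (\ref{eqn:Fulton}).
By Jouanolou's trick this gives the same group for affine $X$.
The Chern classes of a vector bundle on $X$ are those of its lift to $X^h$.
The colimit (\ref{eqn:Fulton}) is not filtered, and we need the corollary to know that a class which is zero in $\CH^n(X)$ is zero on some \'etale neighbourhood.

\section{The Moving Lemma}

\begin{proposition}[Moving Lemma]
\label{prop:Moving}
Let $\M$ be a twisted sheaf on a smooth affine scheme $U$, and let $Z\subset U$ be closed of dimension $<i$.
Then every class $y\in H^i(U,\M)$ vanishes on an affine open neighbourhood of $Z$.
\end{proposition}

\begin{proof}
Every open neighbourhood of $Z$ contains a principal one, so it suffices to find a support of $y$ disjoint from $Z$.
We can assume that $Z\neq\emptyset$ and that $U$ is connected of dimension $N\geq i\geq 1$.
Let $W$ be a support of codimension $\geq i$ which meets $Z$.
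We will construct a support $W_1$ with $\dim(W_1\cap Z)<\dim(W\cap Z)$.
The proposition then follows by induction.

{\em Choice of a projection.}
Choose a closed point on each irreducible component of $W\cap Z$, and let $\Sigma_0$ be the set of these points.
Let $\Lambda\subset\OO(U)$ be the space of polynomials of degree $\leq 3$ for some closed embedding of $U$ in an affine space.
For distinct closed points $z,w$, the map $\Lambda\to \OO/\mathfrak{m}_z^2\times\OO/\mathfrak{m}_w^2$ is surjective.
We claim that a general element $\pi:U\to\A^{N-1}$ of $\Lambda^{N-1}$ has the following properties.
\begin{enumerate}
\item[(a)]
It is finite on $W$ and smooth at the points of $\Sigma_0$.
\item[(b)]
There are only finitely many pairs of distinct closed points $(z,w)\in Z\times W$ with $\pi(z)=\pi(w)$, and $\pi$ is smooth at both members of each such pair.
\end{enumerate}
Property (a) is standard since $\dim W\leq N-1$.
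For (b), note that $\dim(Z\times W)\leq N-1$ and that $\pi(z)=\pi(w)$ imposes $N-1$ independent linear conditions on $\pi$.
So the variety of triples $(z,w,\pi)$ has dimension at most $\dim\Lambda^{N-1}$.
The triples for which $\pi$ is not smooth at $z$ or at $w$ form a subset of dimension less than $\dim\Lambda^{N-1}$.
This proves the claim.

Let $\Sigma$ be the union of $\Sigma_0$ and the set of points $z$ occurring in (b).
Put
$$W'=\pi^{-1}\pi(W),\qquad \Sigma'=\Sigma\cup(W\cap\pi^{-1}\pi(\Sigma)).$$
Then $W'$ is closed, $W'\cap Z=(W\cap Z)\cup\Sigma$, and $\pi$ is smooth at the points of the finite set $\Sigma'$.
Choose $t\in\OO(U)$ which is injective on $\Sigma'$ and such that $\ffi=(\pi,t)$ is \'etale at $\Sigma'$.
Let $U_1$ be an open neighbourhood of $\Sigma'$ on which $\ffi$ is \'etale and $\M$ is isomorphic to its type $M$.

{\em Effacement.}
Let $B$ be the semi-localisation of $\A^{N-1}$ at $\pi(\Sigma)$, and denote base change to $B$ by a subscript.
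The scheme $W_B$ is finite over $B$, and its closed points lie in $\Sigma'$.
So it is contained in $(U_1)_B$.
The finite map $\ffi:W_B\to\A^1_B$ is unramified and injective on closed points, all of which are rational.
By Nakayama's lemma it is a closed immersion.
Let $\bar{W}$ be its image.
The preimage of $\bar{W}$ in $(U_1)_B$ is \'etale over $\bar{W}$ and has the section $W_B$.
So it is a disjoint union $W_B\sqcup W''$.
Since $t$ is injective on $\Sigma'$, the set $W''$ does not meet $\Sigma$.
Put $U_2=(U_1)_B-W''$.
By excision,
$$\ffi^*:H^i_{\bar{W}}(\A^1_B,M)\stackrel{\cong}{\longrightarrow} H^i_{W_B}(U_2,M).$$
Let $D=\pi(W)\cap B$.
The map
$$H^i_{\bar{W}}(\A^1_B,M)\longrightarrow H^i_{\A^1_D}(\A^1_B,M)$$
is zero.
Indeed, every section of $\A^1_B\to B$ induces an isomorphism of the target with $H^i_D(B,M)$, and a constant section with value outside $t(\Sigma')$ misses $\bar{W}$.

Now lift $y$ to $H^i_W(U,\M)$ and consider the image of the lift in $H^i_{W'}(U,\M)$.
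We have shown that it vanishes on $U_2$, hence on an open neighbourhood $U_3\subset U$ of $\Sigma$.
So $W_1=W'-U_3$ is a support of $y$.
The set $W_1\cap Z$ is contained in $W\cap Z$ and contains none of its irreducible components.
\end{proof}

\section{Quadric bundles}
\label{sec:Quadric}

Projective modules will be finitely generated and of constant rank.
Recall that a {\em quadratic space} is a projective module $V$ with a quadratic form $q$ whose polar form $b$ is non-degenerate.
The hyperbolic space $H(P)$ is $P\oplus P^{*}$ with $q(x,\xi)=\xi(x)$.
We call $V$ {\em stably hyperbolic} if $V\perp H(P)\cong H(P')$ for some $P$ and $P'$, that is, if its Witt class is zero.
Over a semi-local ring such a space is hyperbolic on a free module, by Witt cancellation \cite[Chapter III, \S 4]{Bae78}.
A {\em symplectic space} is a projective module with a non-degenerate alternating form.
Over a semi-local ring it is a sum of hyperbolic planes.

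For a quadratic space $V$ on $U$, let $Q(V)\subset V$ be the smooth affine $U$-scheme defined by $q=1$.
A section of $Q(H(E))$ is a pair $(x,\xi)$ with $\xi(x)=1$.
So $Q(H(E))$ has a section if and only if $E$ has a free summand of rank $1$, and the projection $Q(H(E))\to E-0$ is a torsor under a vector bundle.
If $E$ is symplectic, the sections of $Q(H(E))$ are the hyperbolic pairs in $E$.
The quadric $Q_{2n-1}=Q(H(k^n))$ is homogeneous in three ways,
$$Q_{2n-1}=SO_{2n}/SO_{2n-1}=SL_n/SL_{n-1}=Sp_n/Sp_{n-2},$$
the last for even $n$, and each of these groups acts transitively on its points over a local ring.

We write $\pi_j$ for $\A^1$-homotopy sheaves, and we assume $n\geq 2$.
By \cite{Mor12}, the space $Q_{2n-1}\simeq\A^n-0\simeq S^{n-1}\wedge\Gm^{\wedge n}$ is $\A^1$-$(n-2)$-connected, its homotopy sheaves are strictly $\A^1$-invariant, and $\pi_{n-1}Q_{2n-1}=K_n^{MW}$.
It is simple, because it is simply connected for $n\geq 3$ and $Q_3=SL_2$.

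Let $V$ be a stably hyperbolic quadratic space of rank $2n$ on a smooth affine scheme $U$.
For smooth affine $k$-schemes $S$ over $U$, put
$$\Q(V)(S)=|\Hom_U(S\times\Delta^{\bullet},Q(V))|.$$
Two sections of $Q(V)$ are {\em homotopic} if they lie in the same component of this space.
For a symplectic space $E$ of rank $n$ we define $\G(E)$ in the same way, with the group scheme $Sp(E)$ in place of $Q(V)$.

\begin{lemma}
\label{lem:Naive}
$\phantom{a}$
\begin{enumerate}
\item
$\Q(V)$ and $\G(E)$ are sheaves of spaces with connected simple stalks.
Their homotopy sheaves are twisted sheaves of types $\pi_jQ_{2n-1}$ and $\pi_jSp_n$.
\item
Homotopic sections of $Q(V)$ are conjugate under an isometry of $V$.
Homotopic hyperbolic pairs in $E$ have isometric orthogonal complements.
\item
We have $\pi_{n-1}\Q(V)\cong K^{MW}_n(L)$ for some line bundle $L$ on $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
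Since $U$ is normal, the Zariski $O_{2n}$-torsor of $V$ reduces to $SO_{2n}$.
For a reductive group $G$ over $k$, the set $H^1(-,G)$ is homotopy invariant on smooth affine schemes \cite[Theorem 1]{AHW18}.
Applied to $SO_{2n-1}$ and $Sp_{n-2}$, this gives (2).

The scheme $Q(V)$ is the fibre over $V$ of the map of Nisnevich classifying spaces $BSO_{2n-1}\to BSO_{2n}$, and $Sp(E)$ is the loop space of $BSp_n$ at $E$.
By \cite[Theorem 2.2.4]{AHW18}, if two presheaves of spaces satisfy affine Nisnevich excision and have homotopy invariant $\pi_0$ on affine schemes, then the singular construction of the fibre of a map between them computes its $\A^1$-localisation on affine schemes.
(The proof uses only a base point of the target.)
So $\Q(V)$ and $\G(E)$ are sheaves, and near any finite set they agree with the $\A^1$-localisations of $Q_{2n-1}$ and $Sp_n$.
By simplicity, their homotopy sheaves are defined without reference to a base point.
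This proves (1).

For (3), consider the action of $SO_{2n}$ on $\pi_{n-1}Q_{2n-1}=K_n^{MW}$.
Over a local ring, $SO_{2n}$ is generated by the root subgroups and the diagonal torus of $GL_n$.
The root subgroups act trivially, by homotopy invariance, and the torus acts by $\langle\det\rangle$.
So the action factors through the image of $t\mapsto\langle t\rangle$, which is the quotient $\Gm/\Gm^2$ by the subsheaf of squares.
On smooth schemes $\Gm^2\cong \Gm/\mu_2$, and $\mu_2$ is a constant sheaf.
Hence $H^2(U,\Gm^2)=0$, and $\Pic(U)\to H^1(U,\Gm/\Gm^2)$ is surjective.
\end{proof}

Recall the obstruction theory of a sheaf of spaces $\Y$ with connected simple stalks; see \cite[\S 7.2]{Lur09} and \cite[Appendix B]{Mor12}.
A section of the Postnikov truncation $\tau_{\leq j-1}\Y$ over $S$ lifts to $\tau_{\leq j}\Y$ if and only if a class in $H^{j+1}(S,\pi_j\Y)$ vanishes.
A homotopy in $\tau_{\leq j-1}\Y$ between two sections of $\tau_{\leq j}\Y$ lifts if and only if a class in $H^j(S,\pi_j\Y)$ vanishes.
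These classes are natural in $S$ and $\Y$.
For $j\geq \dim S$, the sheaves $\Y$ and $\tau_{\leq j}\Y$ have the same homotopy classes of sections over $S$.

For $\Y=\Q(V)$ the first of these classes are the {\em primary obstruction} and the {\em difference class} of two sections $v,w$,
$$o(V)\in H^n(U,\pi_{n-1}\Q(V)),\qquad \delta(v,w)\in H^{n-1}(U,\pi_{n-1}\Q(V)).$$
We have $\delta(u,v)+\delta(v,w)=\delta(u,w)$.
Moreover, $\delta(v,-)$ identifies the homotopy classes of sections of $\tau_{\leq n-1}\Q(V)$ with $H^{n-1}(U,\pi_{n-1}\Q(V))$.

\begin{lemma}
\label{lem:DivNearZ}
Let $n\geq 3$ and $r\geq 1$.
Let $Z$ be a closed subset of dimension $\leq n-1$ of a smooth affine scheme $U$, and let $L$ be a line bundle on $U$.
Then every class $y\in H^{n-1}(U,K^{MW}_n(L))$ is divisible by $r$ on an open neighbourhood of $Z$.
\end{lemma}

\begin{proof}
We will repeatedly replace $U$ by an affine open neighbourhood of $Z$.
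Put $P=L\oplus\OO^{n-2}$ and $E=\OO\oplus P$.
For a section $p$ of $P$, let
$$\epsilon(p)\in H^{n-1}_{\{p=0\}}(U,K^{MW}_{n-1}(L))$$
be the pull-back of the Thom class of $P$ along $p$.
If $(a,p)$ is a nowhere vanishing section of $E$, then $a$ is invertible near $\{p=0\}$, and we can form
$$\theta(a,p)=\epsilon(p)\cdot[a]\ \in H^{n-1}(U,K^{MW}_n(L)).$$
This is the pull-back of a universal class on $E-0$.
In particular, it is homotopy invariant.
Where $L$ is trivial, the universal class is the fundamental class of the target of the standard equivalence
$$\A^n-0\ \simeq\ \Gm\wedge\big(\A^{n-1}/(\A^{n-1}-0)\big).$$
So $\theta$ identifies $\tau_{\leq n-1}\Q(H(E))$ with the Eilenberg-MacLane sheaf $K(K^{MW}_n(L),n-1)$.
The obstructions to lifting $y$ to $\Q(H(E))$ have degree $\geq n+1$.
By Proposition \ref{prop:Moving}, we can therefore assume that $y=\theta(a,p)$.

By homotopy invariance, $\theta(a,p)$ does not change if we replace $p$ by $p+ap'$ with $p'\in P$.
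Nor does it change if we add to $a$ an element of the ideal $I_p$ of the zero scheme of $p$.
Give $Z$ its reduced structure, with ideal $J$.
Take $p'$ general in a finite dimensional space of sections which surjects onto $P/\mathfrak{m}^2_zP$ for all closed points $z$.
The section $p+ap'$ has no zeros on $\{a=0\}$.
Since $P$ has rank $n-1\geq\dim Z$, the usual dimension count shows that its zeros on $Z_a$ are finitely many smooth points of $Z$, and that they are transversal.
So we can assume that $J+I_p$ is the ideal of a finite reduced scheme.

On this scheme the unit $a$ has an $r$-th root.
Hence $a\equiv c^r+j$ modulo $I_p$, with $c\in\OO(U)$ and $j\in J$.
The section $(c,p)$ has no zeros on $Z$.
After shrinking $U$, there is $\beta$ with $\beta c^r\equiv 1$ modulo $I_p$, and $t=1+\beta j$ is a unit.
Then $a\equiv tc^r$ modulo $I_p$.
Since $\langle -1\rangle=1$, we have $[tc^r]=[t]+r\langle t\rangle[c]$, and so
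$$y=\theta(tc^r,p)=\epsilon(p)\cdot[t]+r\,\langle t\rangle\,\theta(c,p).$$
As $t$ is a unit on all of $U$, the first summand depends only on the image of $\epsilon(p)$ in cohomology without support.
That image is independent of $p$, and it is zero because $P$ has a nowhere vanishing section.
\end{proof}

\section{The Vanishing Theorem}

\begin{definition}
Let $X$ be a reduced affine scheme.
An {\em ambient space} of $X$ is a closed immersion $X\subset U$ with $U$ smooth and affine.
A {\em refinement} of $U$ is a map $U'\to U$ of ambient spaces, compatible with the inclusions of $X$, such that $\dim U'\leq\dim U$.
A cohomology class on $U$ is {\em negligible} if it vanishes on some refinement.
\end{definition}

Refinements can be composed.
The bound on their dimension ensures that an argument by obstruction theory ends after finitely many refinements.

\begin{theorem}[Vanishing]
\label{thm:Vanishing}
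Let $d\geq 3$, and let $X$ be a reduced affine scheme of dimension $\leq d$.
Let $\M$ be a twisted sheaf of type $M$ on an ambient space $U$ of $X$.
Every class in $H^i(U,\M)$ is negligible in each of the following cases.
\begin{enumerate}
\item
\label{van:1}
$i>d$.
\item
\label{van:2}
$i=d$, and $M_{-d}(k)$ is a torsion group.
\item
\label{van:3}
$i=d-1$, and $\M=K^{MW}_d(L)/\ell$ for a line bundle $L$ and a prime $\ell$.
\end{enumerate}
\end{theorem}

The previous two sections allow us to move the support of a class away from the singularities of $X$.
The next lemma shows that such a class is controlled by its restriction to the smooth locus.

\begin{lemma}[Dilatation Lemma]
\label{lem:Dilatation}
Let $X\subset U$ and $\M$ be as in Theorem \ref{thm:Vanishing}, and let $f,g\in\OO(U)$.
Assume that $X_f$ is smooth, that $\M\cong M$ over $U_f$, that $g$ is not a zero divisor on $X$, and that $X\cap\{g=0\}\subset X_f$.
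If $\tilde{y}\in H^i_g(U,\M)$ restricts to zero in $H^i_g(X_f,M)$, then its image in $H^i(U,\M)$ is negligible.
\end{lemma}

\begin{proof}
Let $I$ be the ideal of $X$, and let $\rho:T\to U$ be the spectrum of the subring
$$\OO(U)[I/g^2]\subset\OO(U_g).$$
The image of this ring in $\OO(X_g)$ is $\OO(X)$.
So the inclusion of $X$ lifts to a closed immersion $X\subset T$.
We have $T_g=U_g$.
Since $I\OO_T\subset g^2\OO_T$, the restriction of $\rho$ to the closed subscheme $\{g^2=0\}$ of $T$ factors through $X$, hence through $X_f$.

We check that $T$ is smooth along $\{g=0\}$.
Near a point of $X\cap\{g=0\}$, the ideal $I$ is generated by functions $x_1,\dots,x_c$ with independent differentials.
Consider the subscheme $T_1\subset U\times\A^c$ with equations $x_j=g^2u_j$.
At points with $g=0$ the differentials of these equations are the $dx_j$.
So $T_1$ is smooth of the same dimension as $U$.
Its subscheme $\{g=0\}$ is $(X\cap\{g=0\})\times\A^c$ and has codimension $1$.
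Hence $g$ is not a zero divisor on $T_1$, and $T_1=T$ over the neighbourhood considered.
It follows that $T$ is a refinement of $U$.

As $X_f$ is smooth and affine, there are an \'etale neighbourhood $T'$ of $\{g^2=0\}$ in $T_f$ and a map $r:T'\to X_f$ which agrees with $\rho$ modulo $g^2$.
We have $r^*g=g(1+gb)$ for some $b$, and after shrinking $T'$ we can assume that $1+gb$ is a unit.
By Lemma \ref{lem:SecondOrder} for the two maps $\rho,r:T'\to U_f$, we obtain
$$\rho^*\tilde{y}=r^*(\tilde{y}|_{X_f})=0\ \in H^i_g(T',M).$$
By excision, the last group is $H^i_g(T,\M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Vanishing}]
Case (\ref{van:1}) is Proposition \ref{prop:Moving} for $Z=X$.
For the other two cases, choose $f\in\OO(U)$ with the following properties.
The scheme $X_f$ is smooth of pure dimension $d$ or empty, $\M\cong M$ over $U_f$, and $Z=X-X_f$ has dimension $\leq d-1$ and meets every irreducible component of $X$.
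To find $f$, pick a smooth point of $X$ on each component of dimension $d$, and take a sufficiently small principal open neighbourhood of these points.

We claim that any $y\in H^i(U,\M)$ vanishes on an open neighbourhood of $Z$.
In case (\ref{van:2}) this is Proposition \ref{prop:Moving}.
In case (\ref{van:3}), put $\K=K^{MW}_d(L)$.
The obstruction to lifting $y$ to $H^{d-1}(U,\K)$ lies in $H^d(U,\ell\K)$.
By Proposition \ref{prop:Moving}, a lift exists on an affine neighbourhood of $Z$.
By Lemma \ref{lem:DivNearZ}, the lift is divisible by $\ell$ on a smaller neighbourhood.
This proves the claim.

So $y$ has a support disjoint from $Z$.
Choose $g\in\OO(U)$ which vanishes on this support and equals $1$ on $Z$.
Then $y$ lifts to $H^i_g(U,\M)$.
The function $g$ does not vanish identically on any component of $X$, and $X\cap\{g=0\}\subset X_f$.
By Lemma \ref{lem:Smooth}, we have $H^i_g(X_f,M)=0$.
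Now Lemma \ref{lem:Dilatation} applies.
\end{proof}

\part{Forms below the stable range}
\label{part:Forms}

\section{Torsion in the homotopy sheaves of quadrics}

To apply Theorem \ref{thm:Vanishing} (\ref{van:2}), we need only rational information about homotopy sheaves.
The next lemma is a consequence of the rational splitting of $SL_n$ in \cite{AFH22}.
We include the argument to make clear that it works in every characteristic.

\begin{lemma}
\label{lem:Rational}
Let $n\geq 2$.
\begin{enumerate}
\item
\label{rat:1}
The groups $(\pi_nQ_{2n-1})_{-n}(k)$ and $(\pi_nQ_{2n-1})_{-n-1}(k)$ are torsion.
\item
\label{rat:2}
The maps $SL_n\to SL$ and $SL_n\to Q_{2n-1}$ induce isomorphisms on the vector spaces $(\pi_{n-1})_{-n}(k)\otimes\QQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Suslin's theorem \cite{Sus77}, for $m\geq 2$ there is a map $\sigma_m:Q_{2m-1}\to SL_m$ with first column $(x_1^{(m-1)!},x_2,\dots,x_m)$.
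Let $\psi$ be its composition with $SL_m\to Q_{2m-1}$.
It induces multiplication by $(m-1)!$ on $\pi_{m-1}=K_m^{MW}$.
We claim that $\psi$ is an isomorphism on all $\pi_j\otimes\QQ$.
For $m=2$ it is an $\A^1$-equivalence.
Let $m\geq 3$, and let $N$ be a strictly $\A^1$-invariant sheaf of $\QQ$-vector spaces.
The reduced cohomology of $Q_{2m-1}$ with coefficients in $N$ is $\Hom(K^{MW}_m,N)$, placed in degree $m-1$.
So $\psi$ induces an isomorphism on it.
Rationalise the $\A^1$-localisation of $Q_{2m-1}$ stalkwise.
If the claim were false, the rationalisation of $\psi$ would have a first non-zero relative homotopy sheaf $N$, which is strictly $\A^1$-invariant.
By the relative Hurewicz theorem, $\Hom(N,N)\neq 0$ would be a relative cohomology group of $\psi$ with coefficients in $N$.
This is a contradiction.

Therefore the long exact sequences of the $\A^1$-fibre sequences $SL_{m-1}\to SL_m\to Q_{2m-1}$ split rationally, and the $\sigma_m$ induce isomorphisms
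$$\bigoplus_{2\leq m\leq r}\pi_jQ_{2m-1}\otimes\QQ\ \stackrel{\cong}{\longrightarrow}\ \pi_jSL_r\otimes\QQ$$
for $j\geq 1$ and $2\leq r\leq\infty$.
The summands with $m>j+1$ are zero.
Take $r=\infty$, so that $\pi_jSL=K_{j+1}$.
The summand with $m=j+1$ is given by a non-zero element of $\Hom(K^{MW}_{j+1},K_{j+1})=K_0(k)=\Z$, that is, by a non-zero multiple of the symbol map.
It is rationally surjective on
$$(K_{j+1})_{-j}(k)=k^{\times}\qquad\text{and}\qquad (K_{j+1})_{-j-1}(k)=\Z.$$
Hence $(\pi_jQ_{2m-1})_{-j}(k)$ and $(\pi_jQ_{2m-1})_{-j-1}(k)$ are torsion for $m\leq j$.
Taking $j=n$ gives (\ref{rat:1}), and taking $j=n-1$ gives (\ref{rat:2}).
\end{proof}

\begin{lemma}
\label{lem:RationalSp}
Let $n\geq 4$ be even, and let $\ffi:\pi_{n-1}Sp_n\to K_n^{MW}$ be induced by $Sp_n\to Q_{2n-1}$.
Then $(\ker\ffi)_{-n}(k)$ is torsion, and $cK_n^{MW}\subset\im\ffi$ for some integer $c\geq 1$.
\end{lemma}

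\begin{proof}
Since $Sp_{m+2}/Sp_m$ is $\A^1$-$m$-connected, we have $\pi_{n-1}Sp_n=\pi_{n-1}Sp$.
Consider the forgetful and hyperbolic homomorphisms $F:Sp\to SL$ and $H:SL\to Sp$.

On homotopy sheaves we have $HF=2$.
This is the relation behind the Additivity Theorem of \cite{Sch24}, and here it can be seen directly.
For a symplectic space $E$ over $k$, the homomorphism
$$Sp(E)\to Sp(E\perp -E):g\mapsto g\oplus g$$
induces twice the stabilisation map, as $-E$ is isometric to $E$ through a scalar.
It takes values in the stabiliser of the diagonal Lagrangian.
Contracting the unipotent radical of this parabolic subgroup gives an $\A^1$-homotopy to $HF$.

The composition $FH$ induces $1+*$ on $K_n$, where $*$ is the duality involution.
This involution is multiplicative and inverts units.
So it acts on the generator $\{t_1,\dots,t_n\}$ of $(K_n)_{-n}(k)$ by $(-1)^n=1$.
Thus $F$ is an isomorphism on $(\pi_{n-1})_{-n}(k)\otimes\QQ$.
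By Lemma \ref{lem:Rational} (\ref{rat:2}), so is $\ffi$.
This proves the first claim.
It also provides an element $s\in(\pi_{n-1}Sp_n)_{-n}(k)$ whose image in $K_0^{MW}(k)=\Z$ is a positive integer $c$.
If we view $s$ as a map $K^{MW}_n\to\pi_{n-1}Sp_n$, then $\ffi s=c$.
\end{proof}

\section{The Euler class and the Splitting Theorem}

Let $V$ be a stably hyperbolic quadratic space of rank $2n\geq 4$ on a connected smooth affine scheme $U$.
By Lemma \ref{lem:Naive} (3), the group of homomorphisms $\pi_{n-1}\Q(V)\to K^M_n$ is infinite cyclic, generated by the epimorphism in (\ref{eqn:MW}).

\begin{definition}[Euler class]
The {\em Euler class} $e(V)\in H^n(U,K^M_n)=\CH^n(U)$ is the image of the primary obstruction $o(V)$ under a generator of this group.
It is defined up to sign.
If $V$ is a stably hyperbolic space on an arbitrary connected affine scheme $X$, then its lift to $X^h$ comes from a stably hyperbolic space on a connected \'etale neighbourhood.
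We define $e(V)\in\CH^n(X)$ to be the image of the Euler class of that space.
For disconnected $X$ we proceed componentwise.
\end{definition}

\begin{lemma}
\label{lem:EulerChern}
For a projective module $P$ of rank $n\geq 2$ we have $e(H(P))=\pm c_n(P)$.
\end{lemma}

\begin{proof}
By naturality we can assume that $P$ is the tautological bundle on an affine Jouanolou device $U$ of a large Grassmannian.
Then $c_n(P)$ has infinite order.
By the Gysin sequence, it generates the kernel of
$$\CH^n(U)\longrightarrow\CH^n(P-0)=\CH^n(Q(H(P))).$$
The Euler class lies in this kernel because of the tautological section.
So it is a multiple of $c_n(P)$.

Conversely, let $\Y$ be the sheaf of null-homotopies of $c_n(P)$.
It is $\A^1$-invariant, its only non-zero homotopy sheaf is $\pi_{n-1}\Y=K^M_n$, and its obstruction class is $\pm c_n(P)$.
A null-homotopy over $Q(H(P))$ gives a map $\Q(H(P))\to\Y$.
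By naturality of obstruction classes, $c_n(P)$ is a multiple of the Euler class.
\end{proof}

\begin{remark}
Let $Y\to U$ be a connected component of the Grassmannian of Lagrangians in $V$.
It has a rational section, so $\CH^n(U)\to\CH^n(Y)$ is injective.
By Lemma \ref{lem:EulerChern} on a Jouanolou device of $Y$, this map sends $e(V)$ to the top Chern class of the tautological Lagrangian, up to sign.
Thus $e(V)$ is the class of Edidin and Graham \cite{EG95}, and it can be computed without homotopy theory.
\end{remark}

We can now prove our main theorem.

\begin{theorem}[Splitting]
\label{thm:Splitting}
Let $X=\Spec A$ be of finite type and of dimension $d$ over an algebraically closed field.
Let $(V,q)$ be a stably hyperbolic quadratic space over $A$ of rank $2n$, where $n\geq\max(2,d-1)$.
Then $q$ represents $1$ if and only if $e(V)=0$ in $\CH^n(X)$.
\end{theorem}

\begin{proof}
We can assume that $X$ is connected.
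We can also assume that it is reduced, since passing to $X_{red}$ changes neither $X^h$ nor the existence of sections of smooth affine schemes.
A section of $Q(V)$ over $X$ extends to an \'etale neighbourhood, on which $o(V)$ then vanishes.
This proves one implication.

Assume that $e(V)=0$.
By Corollary \ref{cor:Fulton}, $V$ extends to a stably hyperbolic space on an ambient space $U$ such that $e(V)=0$ in $\CH^n(U)$.
We apply Theorem \ref{thm:Vanishing} with $n+1\geq 3$ as the bound for $\dim X$.

By (\ref{eqn:MW}), the primary obstruction $o(V)$ comes from $H^n(U,K^{MW}_{n+1}(L)/2)$.
It is negligible by Theorem \ref{thm:Vanishing} (\ref{van:3}).
After a refinement we can therefore choose a section of $\tau_{\leq n-1}\Q(V)$.
The next obstruction lies in $H^{n+1}(U,\pi_n\Q(V))$.
It is negligible by Theorem \ref{thm:Vanishing} (\ref{van:2}) and Lemma \ref{lem:Rational} (\ref{rat:1}).
All further obstructions have degree $>n+1$ and are negligible by Theorem \ref{thm:Vanishing} (\ref{van:1}).
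As the dimension of $U$ never increases, finitely many steps lead to a refinement $U'$ for which the space $\Q(V)(U')$ is not empty.
By the definition of that space, $Q(V)$ has a section over $U'$.
Its restriction to $X$ is a vector $v$ with $q(v)=1$.
\end{proof}

\begin{corollary}[Murthy's conjecture for singular varieties]
\label{cor:Murthy}
Let $X=\Spec A$ be as in Theorem \ref{thm:Splitting}, and let $n\geq\max(1,d-1)$.
\begin{enumerate}
\item
A projective $A$-module $P$ of rank $n$ has a free summand of rank $1$ if and only if $c_n(P)=0$ in $\CH^n(X)$.
\item
A symplectic space $E$ of rank $n$ over $A$ splits off a hyperbolic plane if and only if $c_n(E)=0$ in $\CH^n(X)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $n=1$ we have $\CH^1(X)=\Pic(X^h)=\Pic(X)$.
For $n\geq 2$, apply Theorem \ref{thm:Splitting} and Lemma \ref{lem:EulerChern} to $H(P)$ and $H(E)$.
\end{proof}

\begin{remark}
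The bound $n\geq d-1$ cannot be improved.
Mohan Kumar \cite{MK85} constructed a stably free module $P$ of rank $2$ on a smooth complex affine fourfold which is not free.
It has $c_2(P)=0$.
Since its determinant is trivial, it has no free summand of rank $1$.
\end{remark}

\section{From Grothendieck-Witt classes to isometry classes}

We now turn from the existence of sections of $Q(V)$ to their uniqueness.

\begin{proposition}
\label{prop:Difference}
Let $n\geq 3$, and let $X$ be a reduced affine scheme of dimension $\leq n$ with ambient space $U$.
Let $V$ be a stably hyperbolic quadratic space of rank $2n$ on $U$, let $v,w$ be sections of $Q(V)$, and let $y\in H^{n-1}(U,\pi_{n-1}\Q(V))$.
\begin{enumerate}
\item
\label{diff:1}
For every integer $c\geq 1$, the class $y$ is divisible by $c$ on some refinement.
\item
\label{diff:2}
On some refinement there is a section $u$ of $Q(V)$ with $\delta(v,u)=y$.
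\item
\label{diff:3}
If $\delta(v,w)=0$, then $v$ and $w$ are homotopic on some refinement.
\end{enumerate}
\end{proposition}

\begin{proof}
We use Theorem \ref{thm:Vanishing} with $d=n$, and we write $\K=\pi_{n-1}\Q(V)\cong K^{MW}_n(L)$.
In (\ref{diff:1}) we can assume that $c=\ell$ is a prime.
The image of $y$ in $H^{n-1}(U,\K/\ell)$ is negligible.
So after a refinement $y$ comes from $H^{n-1}(U,\ell\K)$.
The obstruction to lifting further along $\ell:\K\to\ell\K$ lies in $H^n$ of a sheaf killed by $\ell$, and it is negligible too.

In (\ref{diff:2}), the class $y$ defines a section of $\tau_{\leq n-1}\Q(V)$, and the obstructions to lifting it have degree $>n$.
In (\ref{diff:3}), the obstructions lie in $H^j(U,\pi_j\Q(V))$ for $j\geq n$.
They are negligible, where for $j=n$ we use Lemma \ref{lem:Rational} (\ref{rat:1}).
\end{proof}

Let $GW_0^-(A)$ be the Grothendieck-Witt group of the form category of projective $A$-modules with alternating forms \cite{Sch21}.
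Two symplectic spaces have the same class in it if and only if they become isometric after adding hyperbolic planes.

\begin{theorem}[Symplectic cancellation]
\label{thm:Symplectic}
Let $A$ be of finite type and of dimension $d$ over an algebraically closed field.
Two symplectic spaces over $A$ of rank $\geq d-2$ with the same class in $GW^-_0(A)$ are isometric.
\end{theorem}

\begin{proof}
We cancel one hyperbolic plane at a time, and spaces of rank $0$ need no argument.
So it suffices to show that two hyperbolic pairs $v,w$ in a symplectic space $E$ of rank $n\geq\max(4,d)$ have isometric complements.
As before, we can assume that $X=\Spec A$ is reduced and that $E$, $v$, $w$ are defined on an ambient space $U$.
We will replace $U$ by refinements without changing notation.

Put $\G=\G(E)$ and $\Q=\Q(H(E))$.
The map $\G\to\Q:\alpha\mapsto\alpha v$ induces a map
$$\ffi:\pi_{n-1}\G\to\pi_{n-1}\Q.$$
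Near any finite set, $(E,v)$ is isometric to the standard space with its standard pair, and $\ffi$ is the map of Lemma \ref{lem:RationalSp}.
So $\ker\ffi$ is a twisted sheaf, and multiplication by some $c\geq 1$ on $\pi_{n-1}\Q$ factors through $\im\ffi$.

By Proposition \ref{prop:Difference} (\ref{diff:1}), we can assume that $\delta(v,w)$ is divisible by $c$.
Then it comes from $H^{n-1}(U,\im\ffi)$.
Classes in $H^n(U,\ker\ffi)$ are negligible, by Lemma \ref{lem:RationalSp} and Theorem \ref{thm:Vanishing} (\ref{van:2}).
So we can assume that $\delta(v,w)=\ffi_*(z)$ for some $z\in H^{n-1}(U,\pi_{n-1}\G)$.

Let $\G'\to\G$ be the $(n-2)$-connected cover at the identity section.
The class $z$ is a section of $\tau_{\leq n-1}\G'=K(\pi_{n-1}\G,n-1)$.
The obstructions to lifting it to $\G'$ have degree $>n$, so we can assume that it lifts.
The image of the lift in $\pi_0(\G(U))$ is represented by an isometry $\alpha$ of $E$.
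Applying $\tau_{\leq n-1}$ to the map $\G'\to\Q$, which sends the identity to $v$, we find
$$\delta(v,\alpha v)=\ffi_*(z)=\delta(v,w).$$
Hence $\delta(\alpha v,w)=0$.
By Proposition \ref{prop:Difference} (\ref{diff:3}), we can assume that $\alpha v$ and $w$ are homotopic.
By Lemma \ref{lem:Naive} (2), the complements of $v$ and $w$ are isometric over $U$, and so over $X$.
\end{proof}

\begin{theorem}[Witt's theorem]
\label{thm:Witt}
Let $A$ be of finite type and of dimension $d$ over an algebraically closed field.
Let $(V,q)$ be a stably hyperbolic quadratic space over $A$ of rank $2n$, where $n\geq\max(3,d)$.
Then any two vectors $v,w\in V$ with $q(v)=q(w)=1$ are conjugate under an isometry of $V$.
\end{theorem}

\begin{proof}
Again we can assume that $\Spec A$ is reduced and that $V$, $v$, $w$ are defined on an ambient space $U$.
For a section $u$ of $Q(V)$, consider the isometry
$$s_u:V\to V:x\mapsto b(x,u)u-x.$$
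It fixes $u$.
We claim that it acts on $\pi_{n-1}\Q(V)$ by $-1$.
Locally we can take $q=\sum x_iy_i$, with $u$ given by $x_1=y_1=1$ and all other coordinates zero.
Then $s_u$ exchanges $x_1$ and $y_1$ and changes the sign of the other coordinates.
This automorphism of $Q_{2n-1}$ is defined over $k$, so it acts on $K_n^{MW}$ by an integer.
That integer can be read off from the action on $H^{n-1}(Q_{2n-1},K^M_n)=\Z$.
A generator is the Gersten cocycle given by the unit $x_1$ on the subvariety $x_2=\dots=x_n=0$.
On this subvariety $y_1=x_1^{-1}$, which proves the claim.

It follows that $\delta(u,s_uv)=\delta(s_uu,s_uv)=\delta(v,u)$, and therefore
$$\delta(v,s_uv)=2\,\delta(v,u).$$
By Proposition \ref{prop:Difference} (\ref{diff:1}) and (\ref{diff:2}), on a refinement we can choose $u$ with $2\,\delta(v,u)=\delta(v,w)$.
Then $\delta(s_uv,w)=0$.
By Proposition \ref{prop:Difference} (\ref{diff:3}) and Lemma \ref{lem:Naive} (2), the vectors $s_uv$ and $w$ are conjugate on a further refinement, and hence over $A$.
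\end{proof}

\end{document}
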